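\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Flow}{\mathcal Flow}
\newcommand{\SSets}{\mathcal{SS}ets}
\newcommand{\Cat}{\mathcal Cat}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\bp}{\mathbf p}
\newcommand{\bk}{\mathbf k}
\newcommand{\bs}{\mathbf s}

\begin{document}

\title[Commuting flows]{Commuting flows as a model for $(\infty,n)$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Topological spaces model $(\infty,0)$-categories. We show that topological spaces with an action of $\R^n$ model $(\infty,n)$-categories: they have a cartesian model structure which is Quillen equivalent, by geometric realization, to the one for $\Theta_n$-spaces. We then show that shearing the action on one factor of a product of pasting diagrams produces their Gray tensor product, and that a generic shear does so exactly when it is totally positive.
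\end{abstract}

\maketitle

\section{Introduction}

The theory of $(\infty,n)$-categories now has many models, and the main ones are known to agree. Bergner and Rezk compared the $\Theta_n$-spaces of \cite{rezktheta} with enriched categories, Segal category objects, and iterated complete Segal spaces \cite{br1}, \cite{br2}, and Barwick and Schommer-Pries characterized their common homotopy theory \cite{bsp}. In each of these models, an object comes with its cells and their pasting diagrams already listed.

When $n=0$ there is also a model of a different kind. A topological space has no cells as part of its structure; they are found inside it. Quillen's equivalence between simplicial sets and spaces thus compares higher groupoids with objects that were of interest for independent reasons. One would like such a theorem for every $n$. The difficulty is that geometric realization appears to forget the directions of all cells.

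In this paper we show that the missing information is a group action. Write the $p$-simplex as
\[ \Delta^p=\{-\infty\leq x_1\leq \cdots\leq x_p\leq \infty\}. \]
Then $\R$ acts on it by translation, compatibly with faces and degeneracies. It follows that $\R^n$ acts on the realization of any $n$-fold simplicial space or $\Theta_n$-space. We call a space with an action of $\R^n$, that is, with $n$ commuting flows, an \emph{$n$-flow}.

Our first result is that the flows remember everything in the strict case. For strict $n$-categories $C$ and $D$, the space of equivariant maps between their classifying spaces deformation retracts onto the set of functors $C\rightarrow D$ (Theorem \ref{rigid}).

Our second result is that realization gives a Quillen equivalence between $\Theta_n$-spaces and $n$-flows, for a cartesian model structure on the category of all $n$-flows (Theorem \ref{model}). The case $n=0$ is Quillen's theorem. In particular, the homotopy category of $(\infty,n)$-categories is a full subcategory of the category of $n$-flows and equivariant homotopy classes of maps. In this model, objects are rest points, and 1-morphisms are orbits of the first flow which join rest points and are fixed by the other flows. Functor categories are spaces of continuous maps with the conjugation action. Opposites are obtained by reversing flows, cores by taking fixed points, and the classifying space by forgetting the action.

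An $n$-flow can also be reparametrized by a matrix, an operation which is not visible in the combinatorial models. Our third result is that it accounts for lax transformations. Let $\theta$ and $\theta'$ be pasting diagrams, let $g$ be a generic upper unitriangular matrix, and let $t\in\R^n$ act on $|\theta|\times|\theta'|$ by $(gt,t)$. The $(\infty,n)$-category of boxes in this flow, transverse to its natural cross-sections, is the Gray tensor product $\theta\otimes\theta'$, naturally in both variables, if and only if $g$ is totally positive (Theorem \ref{gray}). For more factors, the condition is positivity of the determinants which Fock and Goncharov use to define positive configurations of flags.

\subsection{Work still to be done}
Our Quillen equivalence starts from the projective version of Rezk's model structure; we do not prove that realization is left Quillen for the injective one. Also, the third result is not a statement about the model structure of the second. Sheared products have orbits whose closures are not globes, so we pass from them to $(\infty,n)$-categories by a different functor, which uses cross-sections. It would be good to have a single model category in which both the cartesian and the sheared products are Quillen bifunctors. Finally, we expect Morse--Smale gradient flows to satisfy the Segal condition, but we do not prove it here.

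\subsection{Related work}
The realization of $\Theta_n$-sets is due to Joyal and Berger \cite{joyal}, \cite{berger}. That homeomorphisms of the interval act on realizations of simplicial sets was observed by Besser, Drinfeld, and Grayson, and we use Drinfeld's description of the points of a realization \cite{drinfeld}. The idea of making a category from a single flow is that of Cohen, Jones, and Segal \cite{cjs}. Given Theorem \ref{rigid}, our model structures are built by the method of orbits of Dwyer and Kan \cite{dk}. Earlier topological approaches to higher categories use directed paths or stratifications \cite{grandis}, \cite{haine}, \cite{afr}, \cite{heidemann}; see also the model of Ayala and Rozenblyum mentioned in \cite{br1}.

Our use of grids follows the construction of bordism categories \cite{luriecob}, \cite{cs}. The Gray tensor product of $(\infty,n)$-categories has several combinatorial constructions, among them \cite{verity}, \cite{campiongray}, and \cite{kn}, and we rely on Campion's. The closest precedent for the role of positivity is the construction of orientals from cyclic polytopes by Kapranov and Voevodsky \cite{kv}.

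\subsection{Outline of the paper}
Section 2 collects the results that we quote. In Section 3 we compute equivariant maps between realizations, and in Section 4 we construct two model structures on $n$-flows. Section 5 introduces flows with cross-sections, and Section 6 treats the Gray tensor product. The van Kampen theorem used there is proved in Section 7.

\section{Background}

Throughout, $n$ is finite. Spaces are $\Delta$-generated; they form a locally presentable cartesian closed category whose colimits are those of topological spaces \cite{fr}. We write $\Flow_n$ for the category of $n$-flows and equivariant maps, and $y\cdot t$ for the action. This category is locally presentable and simplicial, with function complexes $\Map(Y,Y')$. It is cartesian closed, the internal hom being the space of all continuous maps with the conjugation action.

We regard $\Theta_n$ as a full subcategory of strict $n$-categories, with nerve functor $N$. An object $\theta=[m](\theta_1,\ldots,\theta_m)$ is a planar tree whose root has $m$ children, the $i$th of which is the root of $\theta_i$. A node with $m$ children has $m+1$ \emph{gaps}. The generating $k$-cells of $\theta$ are the pairs consisting of a node $s$ of height $k$ and one of its gaps. The source and target of such a cell are the gaps immediately to the left and right of $s$. The \emph{faces} of a generating cell are the cell itself and its iterated sources and targets. The linear tree of height $k$ is the globe $D_k$.

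\begin{theorem}\cite{rezktheta}\label{rezk}
There is a set $\mathcal T_n$ of maps, expressing the Segal and completeness conditions, such that the localization $\Theta_nSp$ of the injective model structure on $\SSets^{\Theta_n^{op}}$ at $\mathcal T_n$ is cartesian. In particular, a product of two weak equivalences is a weak equivalence.
\end{theorem}

Let $\Theta_nSp_f$ be the localization of the projective structure with the same weak equivalences, and let $\Cat_n$ be the underlying $\infty$-category.

The functor $\delta\colon{\bf \Delta}^n\rightarrow\Theta_n$ is given inductively by $\delta[p_1,\ldots,p_n]=[p_1](\theta,\ldots,\theta)$, where $\theta=\delta[p_2,\ldots,p_n]$. For a strict $n$-category $D$, the $n$-fold simplicial set $\delta^*ND$ is the nerve of $D$ regarded as an $n$-fold category, and $\delta^*N$ is fully faithful. A map of simplicial spaces is a \emph{Segal equivalence} if it is a weak equivalence in the Segal space model structure of \cite{rezk}.

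\begin{theorem}\cite{bsp}, \cite{br2}, \cite{haugseng}\label{nfold}
The functor $\delta^*$ identifies $\Cat_n$ with the $\infty$-category of $n$-fold complete Segal spaces.
\end{theorem}

We write $L$ for the resulting localization from $n$-fold simplicial spaces to $\Cat_n$. It preserves colimits. It inverts any map which is a Segal equivalence in one direction for all values of the other indices. It takes the boundary inclusion of $\Delta[1,\ldots,1,0,\ldots,0]$, with $j$ entries equal to $1$, to $\partial D_j\rightarrow D_j$.

Finally, we recall the Gray tensor product, following Steiner \cite{steiner}. Let $\lambda\theta$ be the augmented chain complex with basis the generating cells of $\theta$ and differential $d$ given by target minus source. For an augmented complex $K$ with basis, a cell of the strict $\omega$-category $\nu K$ is a family of nonnegative chains $x_j^\pm\in K_j$, almost all zero, such that $dx_{j+1}^\pm=x_j^+-x_j^-$ and $x_0^\pm$ has augmentation $1$. Composition along an $i$-cell adds the chains of degree greater than $i$. The strict Gray tensor product is
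\[ \theta_1\otimes\cdots\otimes\theta_r=\nu(\lambda\theta_1\otimes\cdots\otimes\lambda\theta_r). \]
The \emph{atom} of a basis element $b$ is the cell whose top chain is $b$ and for which $x_j^+$ and $x_j^-$ have disjoint supports in each lower degree. We need the following case of Campion's theorems on strongly loop-free Steiner complexes.

\begin{theorem}\cite{campionpaste}, \cite{campiongray}\label{campion}
The strict Gray tensor product of $\theta_1,\ldots,\theta_r$ is also their Gray tensor product as $(\infty,\omega)$-categories. Let $K'\subset K$ be subcomplexes of $\lambda\theta_1\otimes\cdots\otimes\lambda\theta_r$, spanned by basis elements and differing by one basis element $b$ of degree $j$. Then the atom of $b$ exhibits $\nu K$ as the pushout $\nu K'\amalg_{\partial D_j}D_j$ of $(\infty,\omega)$-categories, and hence in $\Cat_n$ when $K$ has dimension at most $n$.
\end{theorem}

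Since the Gray tensor product preserves colimits in each variable, it is determined by its restriction to these objects.

\section{Flows on geometric realizations}

Let $\Delta^p$ be as in the introduction. For $\alpha\colon[p]\rightarrow[q]$, the $i$th coordinate of $\alpha_*x$ is $x_k$ if $\alpha(k-1)<i\leq\alpha(k)$. It is $-\infty$ if $i\leq\alpha(0)$ and $\infty$ if $i>\alpha(p)$. This is the usual cosimplicial space. Its structure maps commute with the flow
\[ x\cdot t=(x_1-t,\ldots,x_p-t) \]
and with the dilations $x\mapsto\mu x$ for $\mu>0$. For $\bp=(p_1,\ldots,p_n)$, put $\Delta^\bp=\prod_a\Delta^{p_a}$, with the $a$th flow acting on the $a$th factor. The realization $|B|$ of any $n$-fold simplicial set or space $B$ is then an $n$-flow with dilations.

For a $\Theta_n$-diagram $X$ of simplicial sets, put $|X|=|\delta^*X|$, and for a strict $n$-category $D$, put $|D|=|ND|$. Realization preserves colimits and finite products. Its right adjoint is given by
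\[ \Sing(Y)_\theta=\Map(|\theta|,Y). \]

\begin{theorem}\label{rigid}
Let $A$ be an $n$-fold simplicial set and $B$ the nerve of an $n$-fold category. For every equivariant map $f\colon|A|\rightarrow|B|$, the equivariant maps
\[ f_\mu(x)=\mu^{-1}f(\mu x) \]
converge, as $\mu\rightarrow\infty$, to the realization of a unique map $A\rightarrow B$. The resulting homotopy, for $\mu\in[1,\infty]$, is a deformation retraction of the space of equivariant maps onto the discrete set $\Hom(A,B)$. In particular, for strict $n$-categories $C$ and $D$, the map
\[ \Hom(C,D)\rightarrow\Map(|C|,|D|) \]
is a weak equivalence.
\end{theorem}

To prove this theorem, we read a point of $|B|$ as a diagram drawn in $\R^n$. By a \emph{cell} of $B$ we mean an element of $B_{1,\ldots,1}$. In each direction $a$, cells have a composition and a source and target, which we regard as cells that are identities in direction $a$. A map between nerves is the same as a function on cells which preserves these operations.

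A \emph{box} is a product $I=I_1\times\cdots\times I_n$ of compact intervals, which may be points. It is \emph{generic} for $x\in\Delta^\bp$ if no endpoint of $I_a$ is a coordinate of $x$ in direction $a$. Counting the coordinates to the left of each endpoint then gives maps $[1]\rightarrow[p_a]$, and so a cell $x(I)$ of $\Delta[\bp]$. For $y=[\sigma,x]\in|B|$, let $y(I)$ be the image of $x(I)$ under $\sigma$. Since $(\alpha_*x)(I)=\alpha\circ x(I)$, this cell is the same for all representatives for which $I$ is generic. The \emph{total cell} $c(y)$ is $y(I)$ for $I$ sufficiently large. We use two observations.

\begin{enumerate}
\item The total cell is constant on orbits. The limits of $y$ under the $a$th flow, at $-\infty$ and at $\infty$, have as total cells the source and target of $c(y)$ in direction $a$. Hence, if the $a$th flow fixes $y$, then $c(y)$ is an identity in direction $a$.

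\item Two points which have the same values on all boxes generic for both are equal. Indeed, by inserting degeneracies we can write them as $[\sigma,x]$ and $[\sigma',x]$, with $x$ an interior point of $\Delta^\bp$ and every $p_a\geq 1$. Then $\sigma$ and $\sigma'$ are the same array of cells.
\end{enumerate}

In the next lemma, $T$ is a simplex with trivial action and $f\colon T\times\Delta^\bp\rightarrow|B|$ is an equivariant map.

\begin{lemma}\label{cluster}
Suppose that $\tau_k\rightarrow\tau$ in $T$, and that $f(\tau_k,u_k)=[\sigma,w_k]$ for a fixed $\sigma$. Let $I^k$ be boxes such that, in each direction, the distance from the endpoints of $I^k$ to the finite coordinates of $u_k$ and $w_k$ tends to infinity. After passing to a subsequence, there is a finite $n$-dimensional array of points $u^i\in\Delta^\bp$ such that $u_k(I^k)$ is the composite of the cells $c(u^i)$, and $[\sigma,w_k](I^k)$ is the composite of the cells $c(f(\tau,u^i))$.
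\end{lemma}

\begin{proof}
Fix a direction $a$. We may assume that each coordinate of $u_k$ or $w_k$ in this direction is always to the left of, always inside, or always to the right of $I^k_a$. We may also assume that the differences of those inside converge in $[-\infty,\infty]$. Put two of them in the same \emph{cluster} if their difference is bounded. The clusters are linearly ordered. Choose a member of each as its position. If there are no coordinates inside, use one empty cluster, positioned at the left endpoint.

For a choice $i=(i_1,\ldots,i_n)$ of one cluster in each direction, let $z^i_k\in\R^n$ be the vector of positions. Then $u_k\cdot z_k^i$ and $w_k\cdot z_k^i$ converge, say to $u^i$ and $w^i$. The finite coordinates of these limits are exactly those belonging to the chosen clusters. Therefore the cells $c(u^i)$ have composite $u_k(I^k)$, and the cells $c(w^i)$ have composite $w_k(I^k)$. By equivariance and continuity, $f(\tau,u^i)=[\sigma,w^i]$.
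\end{proof}

Notice that if the cluster $i_a$ contains no coordinate of $u_k$, then the $a$th flow fixes $u^i$. By (1), the corresponding slices of both arrays consist of identities in direction $a$. We can delete such slices without changing the composites, provided that one slice is left in each direction.

\begin{proof}[Proof of Theorem \ref{rigid}]
First let $f\colon T\times\Delta^\bp\rightarrow|B|$ be as above. Its image lies in the realization of a finite subobject of $B$, which is compact, metrizable, and closed under dilation. Thus any sequence in the image has a subsequence of the form $[\sigma,w_k]$ with $\sigma$ fixed.

For a cell $e$ of $\Delta[\bp]$, let $S_e=\{u\mid c(u)=e\}$. This set is given by prescribing which coordinates are $-\infty$, finite, and $\infty$, so it is convex. We claim that $c(f(\tau,u))$ is constant on $T\times S_e$. Let $(\tau_k,u_k)\rightarrow(\tau,u)$ in $T\times S_e$, and apply Lemma \ref{cluster} to boxes containing all finite coordinates. In each direction, the finite coordinates of $u_k$ lie in a single cluster. After deleting slices, only one point $u^i$ is left, and it is a translate of $u$. Hence $c(f(\tau_k,u_k))=c(f(\tau,u))$ along a subsequence. So the function is locally constant, and the claim follows. Denote its value by $\varphi(e)$.

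By (1) and continuity, $\varphi$ preserves sources and targets. Suppose that $e$ is the composite, in direction $a$, of two cells $e'$ and $e''$ which are not identities in that direction. Choose $u\in S_e$, and obtain $u_k$ by adding $k$ to the finite coordinates in direction $a$ which belong to $e''$. Apply the lemma to large boxes and delete slices. The first array becomes $(e',e'')$, and the second becomes $(\varphi(e'),\varphi(e''))$, with composite $\varphi(e)$. Thus $\varphi$ is a map $\Delta[\bp]\rightarrow B$.

Now let $\tau_k\rightarrow\tau$, $x_k\rightarrow x$, and $\mu_k\rightarrow\infty$. We show that
\begin{equation}\label{limit}
\mu_k^{-1}f(\tau_k,\mu_kx_k)\rightarrow[\varphi,x].
\end{equation}
Put $u_k=\mu_kx_k$. By compactness, it suffices to treat a subsequence along which $f(\tau_k,u_k)=[\sigma,w_k]$ and $\mu_k^{-1}w_k$ converges to some $w$. Let $I$ be generic for $x$ and $w$. The boxes $I^k=\mu_kI$ satisfy the hypothesis of the lemma. For large $k$ we have $u_k(I^k)=x(I)$ and $w_k(I^k)=w(I)$. Hence $[\sigma,w](I)$ is the composite of the cells $\varphi(c(u^i))$, which is $\varphi(x(I))$. By (2), $[\sigma,w]=[\varphi,x]$, proving \eqref{limit}.

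Therefore $f_\mu$ extends continuously to $T\times\Delta^\bp\times[1,\infty]$, with value $|\varphi|$ at $\mu=\infty$ for every $\tau$. For general $A$, apply this result to each multisimplex. The maps $\varphi$ are determined by their realizations, so they are compatible and define a map $A\rightarrow B$. Since the space of equivariant maps is $\Delta$-generated, the homotopy is continuous and the map to $\Hom(A,B)$ is locally constant. Realizations of maps $A\rightarrow B$ commute with dilation, so the homotopy fixes them.
\end{proof}

\section{Two model structures for $n$-flows}

Call a map $f$ of $n$-flows a \emph{categorical equivalence} if $\Sing(f)$ is a weak equivalence in $\Theta_nSp$. We give two model structures with these weak equivalences. The first has the simpler fibrant objects, and the second is cartesian. Let $\Theta_n^\times$ be the full subcategory of strict $n$-categories on the finite products of objects of $\Theta_n$. For $\mathcal O=\Theta_n$ or $\Theta_n^\times$, define
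\[ I_{\mathcal O}=\{|A|\times\partial\Delta^m\rightarrow|A|\times\Delta^m \mid A\in\mathcal O,\ m\geq 0\}, \]
where the action on the second factor is trivial.

\begin{theorem}\label{model}
There are left proper combinatorial simplicial model structures $\Flow_{n,f}$ and $\Flow_{n,c}$ on $\Flow_n$, whose weak equivalences are the categorical equivalences and whose cofibrations are generated by $I_{\Theta_n}$ and $I_{\Theta_n^\times}$, respectively. They have the following properties.
\begin{enumerate}
\item Realization and identity functors give a chain of Quillen equivalences
\[ \Theta_nSp\leftrightarrows\Theta_nSp_f\rightleftarrows\Flow_{n,f}\rightleftarrows\Flow_{n,c}. \]
\item An $n$-flow $Y$ is fibrant in $\Flow_{n,f}$ if and only if $\Sing(Y)$ satisfies the Segal and completeness conditions, formulated with homotopy pullbacks.
\item The model structure $\Flow_{n,c}$ is cartesian.
\end{enumerate}
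\end{theorem}

We obtain these structures by localization. Give $\SSets^{\mathcal O^{op}}$ the projective model structure, and consider the adjoint pair
\[ F\colon\SSets^{\mathcal O^{op}}\rightleftarrows\Flow_n\colon S,\qquad S(Y)_A=\Map(|A|,Y). \]

\begin{lemma}\label{orbit}
The functor $S$ takes pushouts along maps of $I_{\mathcal O}$ to homotopy pushouts, and preserves transfinite compositions of such pushouts.
\end{lemma}

\begin{proof}
Let $A'\in\mathcal O$. The space $|A'|$ is compact and connected. Every invariant continuous real function on it is constant, since each point of $\Delta^\bp$ flows to a vertex and the vertices are connected by orbit closures.

Let $Y'$ be obtained from $Y$ by attaching $|A|\times\Delta^m$, and regard $\Delta^m$ as a unit ball. The radius extends to an invariant function $\rho\colon Y'\rightarrow[0,1]$ which is $1$ on $Y$. Put $U=\{\rho>0\}$ and $V=\{\rho<1\}$. The function $\rho$ is constant on the image of any equivariant map $|A'|\rightarrow Y'$. So the spaces of such maps into $U$ and into $V$ form an open cover of the space of all of them. Thus $S(Y')$ is the homotopy pushout of $S(U)$ and $S(V)$ over $S(U\cap V)$. Radial homotopies give equivariant homotopy equivalences $U\simeq Y$, $V\simeq|A|\times\Delta^m$, and $U\cap V\simeq|A|\times\partial\Delta^m$, which proves the first statement.

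The maps $Y\rightarrow Y'$ are closed $T_1$ inclusions. The second statement therefore follows from compactness of $|A'|$ \cite[2.4.2]{hovey}.
\end{proof}

\begin{prop}\label{level}
There is a left proper combinatorial simplicial model structure on $\Flow_n$ whose weak equivalences and fibrations are created by $S$. For this structure, $(F,S)$ is a Quillen equivalence.
\end{prop}

\begin{proof}
Every $S(Y)$ is fibrant, and the space of paths in $Y$ is a path object. Hence the projective structure transfers, by Quillen's path object argument, and $I_{\mathcal O}$ generates the cofibrations. Left properness follows from Lemma \ref{orbit}.

The unit $X\rightarrow SFX$ is a weak equivalence when $X$ is representable, by Theorem \ref{rigid}. The same holds for the product of a representable with $\partial\Delta[m]$ or $\Delta[m]$, because invariant functions on each $|A'|$ are constant. By Lemma \ref{orbit} it then holds for cell complexes, and so for all cofibrant $X$. Since $S$ creates weak equivalences, the pair is a Quillen equivalence.
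\end{proof}

\begin{proof}[Proof of Theorem \ref{model}]
Let $i\colon\Theta_n\rightarrow\mathcal O$ be the inclusion and $Q$ a projective cofibrant replacement. The restriction $i^*$ preserves homotopy colimits, satisfies $i^*i_!\cong\mathrm{id}$, and takes the presheaf $h_A$ represented by $A$ to $NA$. Localize $\SSets^{\mathcal O^{op}}$ at the maps $i_!Q\mathcal T_n$ and the maps $i_!QNA\rightarrow h_A$.

The functor $i^*$ takes these maps, and hence all local equivalences, to weak equivalences of $\Theta_nSp$. The functor $i_!Q$ takes weak equivalences of $\Theta_nSp$ to local equivalences. The counit $i_!Qi^*X\rightarrow X$ is a local equivalence for representable $X$, and hence for all $X$ by passing to homotopy colimits. Therefore a map is a local equivalence if and only if its restriction is a weak equivalence in $\Theta_nSp$.

Now localize the structure of Proposition \ref{level} at the images of these maps under $F$ \cite[A.3.7.3]{htt}. The pair $(F,S)$ remains a Quillen equivalence \cite[3.3.20]{hirsch}. Before localization, $S$ preserves all weak equivalences and induces an equivalence of homotopy theories. So it preserves and reflects local objects and local equivalences. As $i^*S=\Sing$, the new weak equivalences are the categorical equivalences.

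The case $\mathcal O=\Theta_n$ gives (2) and the middle equivalence in (1). Each of the other two adjunctions compares structures with the same weak equivalences and nested classes of cofibrations.

For (3), the one-point flow is cofibrant, and $|A|\times|A'|\cong|A\times A'|$. Thus the pushout product of two cofibrations is a cofibration. Since $\Sing$ preserves products, Theorem \ref{rezk} shows that the product of a categorical equivalence with any $n$-flow is a categorical equivalence. The generating cofibrations have cofibrant sources. By the two-out-of-three property, their pushout products with an acyclic cofibration are therefore acyclic, and the same follows for all cofibrations.
\end{proof}

\begin{cor}
Every $(\infty,n)$-category is equivalent to $\Sing(Y)$ for an $n$-flow $Y$ which is fibrant and cofibrant in $\Flow_{n,c}$, and such a $Y$ is unique up to equivariant homotopy equivalence. For two such flows, the equivariant maps $Y\rightarrow Y'$ form the space of functors. The flow of all continuous maps $Y\rightarrow Y'$ represents the $(\infty,n)$-category of functors.
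\end{cor}

Several other constructions have simple descriptions in this model.

\begin{prop}
Let $Y$ be an $n$-flow.
\begin{enumerate}
\item Reversing the $k$th flow reverses the $k$-cells of $\Sing(Y)$.
\item The restriction of $\Sing(Y)$ to $\Theta_k$ is $\Sing$ of the fixed set of the last $n-k$ flows.
\item For rest points $y$ and $y'$, let $Y(y,y')$ be the $(n-1)$-flow of paths $[-\infty,\infty]\rightarrow Y$ from $y$ to $y'$ which follow the first flow. The fiber of $\Sing(Y)_{[1](-)}$ over $(y,y')$ is $\Sing(Y(y,y'))$.
\item If $X$ is cofibrant in $\Theta_nSp_f$, then the underlying space of $|X|$ represents the $\infty$-groupoid obtained by inverting all cells of $X$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), negate the coordinates in direction $k$ and reverse their order. For (2), the last $n-k$ flows act trivially on $|\theta|$ when $\theta\in\Theta_k$. For (3), the flow $|[1](\theta)|$ is $\Delta^1\times|\theta|$ with each end collapsed to a point. For (4), each $|\theta|$ is contractible, as we recall below, so $|X|$ is the homotopy colimit of $X$.
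\end{proof}

\section{Flows with cross-sections}

The functor $\Sing$ sees only those orbits which compactify to globes. To treat sheared products, we use bounded pieces of orbits instead. We identify $\R^j$ with the span of the first $j$ coordinates of $\R^n$.

\begin{definition}
\emph{Cross-sections} for an $n$-flow $Y$ are closed sets $Y=Z_0\supseteq Z_1\supseteq\cdots\supseteq Z_n$ such that $\{t\in\R^j\mid y\cdot t\in Z_j\}$ is finite for all $y$ and $j$. We put $Z_{n+1}=\varnothing$.
\end{definition}

Let $C_p=\{t_0\leq\cdots\leq t_p\}\subseteq\R^{p+1}$. These spaces form a simplicial space, by omitting and repeating entries. A \emph{grid} is a point $(t^a_i)$ of $C_\bp=\prod_aC_{p_a}$. Its box is $I=\prod_a[t^a_0,t^a_{p_a}]$, and its \emph{$a$-cuts} are the intersections of $I$ with the hyperplanes $t_a=t^a_i$. The grid is \emph{adapted} to $y$ if $y\cdot H$ is disjoint from $Z_a$ for every $a$ and every $a$-cut $H$.

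\begin{definition}
For an open set $W\subseteq Y$, let $\Gamma(W)_\bp$ be the open subset of $Y\times C_\bp$ consisting of points $y$ with an adapted grid such that $y\cdot I\subseteq W$. The \emph{fundamental $(\infty,n)$-category} of $W$ is $\Pi(W)=L\Gamma(W)$.
\end{definition}

This construction is functorial for equivariant maps $f$ such that $f^{-1}(Z_j)\subseteq Z_j$. We need the following van Kampen theorem, whose proof we defer to Section \ref{vkproof}.

\begin{prop}\label{vk}
For open sets $W_1,W_2\subseteq Y$, the map
\[ \Pi(W_1)\amalg_{\Pi(W_1\cap W_2)}\Pi(W_2)\rightarrow\Pi(W_1\cup W_2) \]
is an equivalence.
\end{prop}

To describe cross-sections for $|\theta|$, we give it coordinates. Let $\theta=[m](\theta_1,\ldots,\theta_m)$. A multisimplex of $\delta^*N\theta$ consists of a map $\alpha\colon[p]\rightarrow[m]$ and a multisimplex of $\delta^*N\theta_i$ for each $\alpha(0)<i\leq\alpha(p)$. Hence
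\begin{equation}\label{coords}
|\theta|=\Big(\Delta^m\times\prod_i|\theta_i|\Big)\Big/\sim,
\end{equation}
where the factor $|\theta_i|$ is forgotten when $x_i=\pm\infty$. Homotopies of the factors $|\theta_i|$ induce homotopies of $|\theta|$, so $|\theta|$ is contractible by induction. Unwinding \eqref{coords}, a point has a coordinate $x_s\in[-\infty,\infty]$ for each node $s$ other than the root. The coordinates of siblings are weakly increasing, and $x_s$ is forgotten if an ancestor of $s$ has an infinite coordinate. The $k$th flow acts on the nodes of height $k$.

Say that a node is \emph{centered} at $y$ if all coordinates on the path from the root to that node, including its own, are zero. The root is always centered. The \emph{depth} of $y$ is the largest height of a centered node.

Let $c_0(y)$ be the value of $y$ on a small box around the origin. It is the composite of the pasting diagram formed by the centered nodes, so its dimension is the depth $k$ of $y$. Its top chain $[c_0(y)]\in(\lambda\theta)_k$ is the sum, over the centered nodes of height $k$, of the gap which contains $0$ among the coordinates of the children. Since $c_0$ is natural in $\theta$, maps in $\Theta_n$ do not increase depth.

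\section{The Gray tensor product and total positivity}

Let $g=(g_1,\ldots,g_r)$ be a tuple of upper unitriangular real $n\times n$ matrices. Suppose that $\bk=(k_1,\ldots,k_r)$ has sum $j\leq n$. Form a matrix from the first $k_r$ rows of $g_r$, followed by the first $k_{r-1}$ rows of $g_{r-1}$, and so on. Let $m_\bk$ be the determinant of its first $j$ columns. We call $g$ \emph{generic} if every $m_\bk$ is nonzero, and \emph{positive} if every $m_\bk$ is positive.

These are determinants of the kind used by Fock and Goncharov \cite{fg}. For a pair $(g_1,1)$, they are the minors of $g_1$ with initial rows and consecutive columns. Their positivity is a standard criterion for $g_1$ to be totally positive, meaning that every minor which does not vanish identically on the unitriangular group is positive \cite{fz}. For an example with any $r$, let $E$ have ones on the superdiagonal and zeros elsewhere, and take $g_i=\exp(s_iE)$ with $s_1>\cdots>s_r$. The $m_\bk$ are then confluent Vandermonde determinants, and are positive.

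For objects $\theta_1,\ldots,\theta_r$ whose dimensions have sum at most $n$, define
\[ Y(\theta_1,\ldots,\theta_r)=|\theta_1|\times\cdots\times|\theta_r|,\qquad (y_i)\cdot t=(y_i\cdot g_it). \]
Let $Z_j$ be the closed set where the depths have sum at least $j$. Consider a tuple $\bs=(s_1,\ldots,s_r)$ of nodes whose heights $\bk$ have sum $j$. Let $E_\bs(y)$ be the set of $t\in\R^n$ such that each $s_i$ is centered at $y_i\cdot g_it$. If it is nonempty, it is defined by prescribing the first $k_i$ coordinates of each $g_it$. For generic $g$ it is therefore the graph of an affine function of $(t_{j+1},\ldots,t_n)$. In particular, the $Z_j$ are cross-sections.

\begin{theorem}\label{gray}
Let $g$ be generic. There is an equivalence
\[ \Pi(Y(\theta_1,\ldots,\theta_r))\simeq\theta_1\otimes\cdots\otimes\theta_r, \]
natural in tuples whose dimensions have sum at most $n$, if and only if $g$ is positive.
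\end{theorem}

When $r=1$, this theorem says that $\Pi$ agrees with $\Sing$ on $|\theta|$. To prove it, we first construct a comparison map by counting intersection points.

A \emph{$j$-box} is a box $Q=I_1\times\cdots\times I_j\times\{(t_{j+1},\ldots,t_n)\}$. Its boundary $\partial Q$ is the union of its faces in the first $j$ directions. It is \emph{transverse} to $y$ if $y\cdot Q$ misses $Z_{j+1}$ and $y\cdot\partial Q$ misses $Z_j$. In that case, define the nonnegative $j$-chain
\[ \omega(y,Q)=\sum_{t\in Q,\ y\cdot t\in Z_j}[c_0(y_1\cdot g_1t)]\otimes\cdots\otimes[c_0(y_r\cdot g_rt)]. \]
This chain is natural in the $\theta_i$, since a map which lowers one of the depths kills the corresponding term.

Equivalently, $\omega(y,Q)$ has one basis element for each tuple $\bs$ of total height $j$ such that $E_\bs(y)$ meets $Q$. This element, the \emph{label} of the intersection point, records the gap of each $s_i$ which contains $0$ there. As $(y,Q)$ varies through transverse pairs, no intersection point can cross $\partial Q$. No label can change either, because $Z_{j+1}$ is avoided. Hence $\omega$ is locally constant.

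\begin{lemma}\label{stokes}
Let $g$ be positive. Let $Q$ be a $(j+1)$-box transverse to $y$, such that $y\cdot H$ misses $Z_j$ for each face $H$ in the first $j$ directions. If $Q^-$ and $Q^+$ are its lower and upper faces in direction $j+1$, then
\[ d\omega(y,Q)=\omega(y,Q^+)-\omega(y,Q^-). \]
\end{lemma}

\begin{proof}
Let $\bs$ have heights $\bk$ with sum $j$. If $E_\bs(y)$ meets $Q$, then it does so in a segment from $Q^-$ to $Q^+$, since it cannot meet the other faces. The right-hand side is the total change of label along these segments, oriented by increasing $t_{j+1}$.

A label changes when a child of some $s_i$ becomes centered. As $y\cdot Q$ misses $Z_{j+2}$, this happens for only one $i$ at a time, and no grandchild is then centered. Let $\bk'$ be obtained from $\bk$ by adding $1$ to $k_i$. By Cramer's rule, the derivative of $(g_it)_{k_i+1}$ along the segment is
\begin{equation}\label{sign}
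(-1)^{k_1+\cdots+k_{i-1}}\,m_{\bk'}/m_\bk.
\end{equation}
The sign comes from moving the new row of $g_i$ past the rows of $g_{i-1},\ldots,g_1$. If this derivative is positive, the gap containing $0$ passes from the left of the child to its right, that is, from source to target. If it is negative, the reverse happens.

The crossing point contributes a label $b_1\otimes\cdots\otimes b_r$ to $\omega(y,Q)$. Since $g$ is positive, the change of label along the segment is
\[ (-1)^{k_1+\cdots+k_{i-1}}\,b_1\otimes\cdots\otimes db_i\otimes\cdots\otimes b_r. \]
If several children are crossed at once, their contributions telescope. Finally, each term of $\omega(y,Q)$ arises in this way exactly once for each $i$ such that $b_i$ has positive degree, namely from the tuple in which the node of $b_i$ is replaced by its parent. The sum of the changes is therefore $d\omega(y,Q)$.
\end{proof}

Suppose that $g$ is positive and that a box $I$, regarded as a grid, is adapted to $y$. For $j<n$, let $x_j^\pm$ be the value of $\omega$ on $I_1\times\cdots\times I_j\times\{(t_{j+1},\ldots,t_n)\}$. Here $t_{j+1}$ is the upper or lower endpoint of $I_{j+1}$, and the later coordinates are arbitrary in their intervals. By local constancy, their choice does not matter. Let $x_n^\pm=\omega(y,I)$.

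By Lemma \ref{stokes}, these chains form a cell of $\theta_1\otimes\cdots\otimes\theta_r$. The faces of $I$ in direction $a$ give its $(a-1)$-dimensional source and target. Since $\omega$ is additive, dividing $I$ by an adapted $a$-cut expresses the cell as a composite along an $(a-1)$-cell. Thus we have a natural, locally constant map from $\Gamma(Y)$ to $\delta^*N(\theta_1\otimes\cdots\otimes\theta_r)$, and so a natural functor
\[ \kappa\colon\Pi(Y(\theta_1,\ldots,\theta_r))\rightarrow\theta_1\otimes\cdots\otimes\theta_r. \]

We next consider globes. Let $Y=Y(D_{k_1},\ldots,D_{k_r})$ and $j=\sum k_i$. The points with all coordinates finite form an invariant open set $O\cong\R^j$. If $o$ is its origin, then $Z_j=\{o\}$ and $Z_{j+1}=\varnothing$.

\begin{lemma}\label{cell}
For generic $g$, a box around the origin which is adapted to $o$ gives an equivalence
\[ \Pi(Y\setminus o)\amalg_{\partial D_j}D_j\simeq\Pi(Y). \]
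If $g$ is positive, then $\kappa$ takes the new cell to the atom of the top basis element.
\end{lemma}

\begin{proof}
Consider a grid adapted to $y$ whose box $I$ contains a point $\tau$ with $y\cdot\tau=o$. For $a\leq j$, the coordinate $\tau_a$ lies in the interior $J_a$ of an interval of the grid, say the $c_a$th. We claim that the adapted pairs with a given $c=(c_1,\ldots,c_j)$ are exactly the pairs with $y\in O$ which satisfy the following condition.
\begin{itemize}
\item[$(*)$] For $1\leq a\leq j$ and each $\bs$ of total height $a$, every point of $E_\bs(y)$ lying over $I_{a+1}\times\cdots\times I_n$ has its $a$th coordinate in $J_a$.
\end{itemize}
Indeed, this part of $E_\bs(y)$ is connected and contains $\tau$. Its first $a$ coordinates cannot leave $J_1\times\cdots\times J_a$ unless it meets a $b$-cut with $b\leq a$, which is excluded because $Z_a\subseteq Z_b$. Conversely, $(*)$ implies that the grid is adapted. Choose a solution of $y\cdot\tau=o$ lying over $I_{j+1}\times\cdots\times I_n$. Applying $(*)$ for $a=j,j-1,\ldots,1$ shows that $\tau_a\in J_a$ for all $a\leq j$. This proves the claim.

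Condition $(*)$ can be tested at the vertices of $I_{a+1}\times\cdots\times I_n$. So it is a finite system of strict linear inequalities in $y$ and the grid. It can be solved by choosing the cuts in directions $n,n-1,\ldots,1$ in turn. Therefore $\Gamma(Y)_\bp$ is the disjoint union of $\Gamma(Y\setminus o)_\bp$ and one nonempty convex open set for each $c$.

Take $y=o$ and an adapted box around the origin of $\R^j$. It defines a map $\Delta[1,\ldots,1,0,\ldots,0]\rightarrow\Gamma(Y)$ which takes the boundary into $\Gamma(Y\setminus o)$. The multisimplices of degree $\bp$ outside the boundary are the tuples of surjections $[p_a]\rightarrow[1]$ for $a\leq j$. These correspond bijectively to the tuples $c$. Thus $\Gamma(Y)$ is levelwise weakly equivalent to the pushout, and applying $L$ gives the first statement.

The top chain of the image of this cell under $\kappa$ is the top basis element. For $l<j$, compute $x_l^\pm$ within $\R^{l+1}$. For each $\bs$ of total height $l$, the set $E_\bs(o)\cap\R^{l+1}$ is a line through the origin, and some $s_i$ has a child. By \eqref{sign}, the coordinate of that child has opposite signs on the two halves of the line, so the two labels differ. Labels belonging to different tuples $\bs$ also differ. Hence $x_l^+$ and $x_l^-$ have disjoint supports, and the cell is the atom.
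\end{proof}

\begin{proof}[Proof of Theorem \ref{gray}]
Suppose first that $g$ is positive, and let $Y=Y(\theta_1,\ldots,\theta_r)$. Let $K$ be a set of tuples of generating cells which is closed under passing to faces; we also write $K$ for the subcomplex that it spans. Define
\[ W_K=\{y\in Y\mid(c_0(y_1),\ldots,c_0(y_r))\in K\}. \]
The cell $c_0(y_i)$ is a generator exactly when the centered nodes form a chain. In that case $c_0$ takes nearby points to its faces, so $W_K$ is open. The comparison map restricts to $\kappa\colon\Pi(W_K)\rightarrow\nu K$.

When $K$ consists of all tuples, $\Gamma(W_K)\rightarrow\Gamma(Y)$ is a levelwise weak equivalence. To see this, add $l\varepsilon$ to the coordinate of the $l$th child of every node. For $\varepsilon>0$, finite coordinates of siblings become distinct, so the whole orbit lies in $W_K$. A compact family of adapted pairs remains adapted for small $\varepsilon$. Thus it suffices to show, by induction on $K$, that $\Pi(W_K)\rightarrow\nu K$ is an equivalence. The case $K=\varnothing$ is trivial.

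Let $b=(b_1,\ldots,b_r)$ be maximal in $K$, with dimensions $\bk$ of sum $j$. Let $B$ be its set of faces. Put $K'=K\setminus b$ and $B'=B\setminus b$. Then $W_K=W_{K'}\cup W_B$ and $W_{K'}\cap W_B=W_{B'}$. The cells $b_i$ define an inclusion of $Y_b=Y(D_{k_1},\ldots,D_{k_r})$ into $W_B$. We claim that it induces levelwise weak equivalences
\[ \Gamma(Y_b)\rightarrow\Gamma(W_B),\qquad\Gamma(Y_b\setminus o)\rightarrow\Gamma(W_{B'}). \]

In each tree, consider the path from the root to the node of $b_i$. Call a node \emph{left} if it is a left sibling of a node on this path, or a child of the last node lying to the left of the gap of $b_i$. Define \emph{right} nodes similarly. Then $Y_b$ is the subspace where the left nodes are at $-\infty$ and the right nodes are at $\infty$. We deform $Y$ onto $Y_b$ in two stages. First contract to points the factors in \eqref{coords} which belong to left and right nodes. Then replace the coordinate $x$ of each left node by $\min(x,-u)$, and that of each right node by $\max(x,u)$, as $u$ runs from $-\infty$ to $\infty$.

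If $y\cdot t\in W_B$, then at $y\cdot t$ the left children of centered nodes have negative coordinates, and the right children have positive ones. So the deformation of $y$ does not change any of the cells $c_0(y_i\cdot g_it)$. It therefore preserves adapted grids in $W_B$ and in $W_{B'}$, which proves the claim.

Proposition \ref{vk} and Lemma \ref{cell} now give
\[ \Pi(W_K)\simeq\Pi(W_{K'})\amalg_{\partial D_j}D_j, \]
and $\kappa$ takes the new cell to the atom of $b$. By Theorem \ref{campion}, $\nu K$ is the corresponding pushout of $\nu K'$. This completes the induction.

Conversely, suppose that $g$ is not positive and that a natural equivalence $\psi$ exists. Choose $\bk$ minimal with $m_\bk<0$. Let $Y=Y(D_{k_1},\ldots,D_{k_r})$, let $b$ be the top basis element, of degree $j$, and let $B'$ consist of the other basis elements. The argument above, applied to $Y\setminus o$ or to smaller globes, uses only minors which are positive. So $\kappa$ is defined in those cases and is an equivalence.

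For each smaller tuple of globes, $\psi\kappa^{-1}$ is an automorphism of their tensor product, and hence fixes the top basis element. By naturality, the composite
\[ \nu B'\xrightarrow{\kappa^{-1}}\Pi(Y\setminus o)\rightarrow\Pi(Y)\xrightarrow{\psi}D_{k_1}\otimes\cdots\otimes D_{k_r} \]
induces the inclusion on chain complexes. Now consider the $j$-cell of Lemma \ref{cell}. At $o$, all the signs \eqref{sign} are reversed, so the top chains of its target and source differ by $-db$. On the other hand, its image under $\psi$ has $j$-chain $qb$ for some $q\geq 0$. Then $q\,db=-db$, which is impossible since $db\neq 0$.
\end{proof}

\section{The van Kampen theorem}\label{vkproof}

It remains to prove Proposition \ref{vk}. We subdivide boxes in one direction at a time, and we begin with two lemmas about a single direction.

\begin{lemma}\label{intervals}
Let $G\subseteq\R$ be open. Let $\mathcal S$ be an open set of intervals $[s,t]$ with endpoints in $G$, which contains $[t,t]$ for every $t\in G$ and is closed under passing to subintervals with endpoints in $G$. Let $\mathcal S^+$ be its closure under concatenation, and put
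\[ E(\mathcal S)_p=\{(t_0,\ldots,t_p)\in C_p\cap G^{p+1}\mid[t_0,t_p]\in\mathcal S\}. \]
Then $E(\mathcal S)\rightarrow E(\mathcal S^+)$ is a Segal equivalence.
\end{lemma}

\begin{proof}
The set $\Lambda=\pi_0G$ is linearly ordered. Let $R$ be the relation on $\Lambda$ which holds when an interval of $\mathcal S$ runs from one component to the other. Let $K(R)$ be the subcomplex of the nerve of $\Lambda$ consisting of the simplices whose first and last vertices are related.

The map $E(\mathcal S)\rightarrow K(R)$ is a levelwise weak equivalence. Indeed, consider the fiber over $(i_0,\ldots,i_p)$. If $i_0=i_p$, then moving all entries to $t_0$ deforms it to that component of $G$. Otherwise it is covered by the convex open sets $\{t_0>s,\ t_p<t\}$, for $[s,t]\in\mathcal S$ with $s\in i_0$ and $t\in i_p$. All finite intersections of these sets are nonempty, so the fiber is contractible.

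The same argument applies to $\mathcal S^+$. By compactness, every interval contained in $G$ belongs to $\mathcal S^+$, so the corresponding relation is the transitive closure $R^+$. The map $K(R)\rightarrow K(R^+)$ is the filtered colimit, over finite subsets $\Lambda'\subseteq\Lambda$, of the maps $K(R|_{\Lambda'})\rightarrow K((R|_{\Lambda'})^+)$. The target of such a map is a disjoint union of simplices. In each of these simplices, the source is a union of faces with consecutive vertices which contains the spine. Such inclusions are Segal equivalences by \cite[10.1]{rezk}.
\end{proof}

\begin{lemma}\label{fiberwise}
Let $P$ be a space, and let $E'\subseteq E\subseteq P\times C_\bullet$ be simplicial subspaces which are open in each degree. If the inclusion of fibers $E'(z)\rightarrow E(z)$ is a Segal equivalence for every $z\in P$, then so is $E'\rightarrow E$.
\end{lemma}

\begin{proof}
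For an open set $V\subseteq P\times C_p$ and a singular simplex $\sigma$ of $C_p$, let $U_\sigma$ be the open set of those $z$ such that $\{z\}\times\operatorname{im}\sigma\subseteq V$. Let $\mathcal F(V)$ be the simplicial presheaf on $P$ given in degree $k$ by the coproduct, over all $k$-simplices $\sigma$, of the presheaves represented by the $U_\sigma$. Its stalk at $z$ is the singular complex of the fiber $V(z)$.

By \cite{di}, there is a colimit-preserving functor $h$ from hypersheaves on $P$ to spaces which takes each open set to its homotopy type. Thus $h\mathcal F(V)$ is the diagonal of the bisimplicial set formed by the singular complexes of the $U_\sigma$. This diagonal consists of the singular simplices of $V$ which lie in a product of open sets contained in $V$. So it is naturally weakly equivalent to $V$.

It therefore suffices to show that $\mathcal F(E')\rightarrow\mathcal F(E)$ is inverted by the Segal localization of simplicial hypersheaves. Indeed, the right adjoint of $h$ preserves Segal objects, so $h$ preserves Segal equivalences. Each stalk functor preserves Segal equivalences for the same reason, and preserves Segal objects because it is left exact. Hence taking stalks commutes with Segal localization. Since equivalences of hypersheaves are detected on stalks, the result follows.
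\end{proof}

\begin{proof}[Proof of Proposition \ref{vk}]
Let $W=W_1\cup W_2$. Call a box $I$ \emph{$0$-small} for $y$ if $y\cdot I$ lies in $W_1$ or in $W_2$. Call it \emph{$a$-small} if it can be divided into $(a-1)$-small boxes by finitely many interior $a$-cuts $H$ such that $y\cdot H$ misses $Z_a$. By induction, these are open conditions which pass to smaller boxes. Let $\Gamma^a\subseteq\Gamma(W)$ consist of the adapted pairs whose box is $a$-small. Then $\Gamma^0$ is levelwise the union of the open sets $\Gamma(W_1)$ and $\Gamma(W_2)$, and so is their homotopy pushout over $\Gamma(W_1\cap W_2)$.

We claim that every $a$-box $Q$ with $y\cdot Q\subseteq W$ is $a$-small. The case $a=0$ is clear. For $a>0$, each slice of $Q$ on which $t_a$ is constant is $(a-1)$-small by induction. By openness and compactness, so is every sufficiently thin slab. Only finitely many $t\in Q$ have $y\cdot t\in Z_a$, so we can divide $Q$ into thin slabs by cuts which avoid them. This proves the claim, and the case $a=n$ gives $\Gamma^n=\Gamma(W)$.

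Finally, we show that $\Gamma^{a-1}\rightarrow\Gamma^a$ is a Segal equivalence in direction $a$. Fix the other indices, and let $P=Y\times\prod_{b\neq a}C_{p_b}$. For $z\in P$, let $\mathcal S$ be the set of intervals whose endpoints, used as the $a$-cuts, complete $z$ to an adapted pair with $(a-1)$-small box. Let $G=\{t\mid[t,t]\in\mathcal S\}$. The hypotheses of Lemma \ref{intervals} hold, and the fibers of $\Gamma^{a-1}$ and $\Gamma^a$ over $z$ are $E(\mathcal S)$ and $E(\mathcal S^+)$. Lemmas \ref{intervals} and \ref{fiberwise} give the assertion. Hence $L$ inverts $\Gamma^0\rightarrow\Gamma(W)$, as required.
\end{proof}

\end{document}
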